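# Rigidity of convex sets in hyperbolic 3-space, and Thurston's conjectures for all finitely generated Kleinian groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove two rigidity theorems for convex subsets of $\mathbb H^3$, one for the induced metric and one for the bending measure. Neither requires a group action or any smoothness. They imply Thurston's two uniqueness conjectures on convex cores for all finitely generated torsion-free Kleinian groups, allowing cusps, degenerate ends and compressible boundary. They also imply that a compact hyperbolic 3-manifold with arbitrary convex boundary is determined by its boundary metric, and that a quasicircle is determined by the gluing map of its convex hull.

## 1. Introduction

The boundary of the convex core of a hyperbolic 3-manifold carries a hyperbolic metric and a measured bending lamination. Thurston conjectured that either one determines the manifold. Elzenaar [El] uses bending laminations to organise quasiconformal deformation spaces, and records that the bending conjecture is open for arbitrary Kleinian groups.

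### Previous results

* **Bending.** Uniqueness was proved for rational laminations by Bonahon–Otal [BO], for punctured torus groups by Series [Se], and for convex cocompact groups by Dular–Schlenker [DS1]. Dular treated singly degenerate surface groups [Du1] and geometrically finite groups [Du2]. The general case is left open in [Du2].
* **Metric on the convex core boundary.** Dular–Schlenker [DS2] recently settled the convex cocompact case.
* **Other convex boundaries.** Pogorelov [Po] proved that compact convex bodies are rigid. For compact manifolds, Schlenker [Sc] treated smooth strictly convex boundary. Prosanov treated Fuchsian manifolds [Pr1] and generic boundaries of polyhedral type [Pr2].
* **Unbounded convex sets.** Luo–Luo–Rao [LLR] and Zhao [Z] proved metric rigidity for ideal boundaries made of round disks and sets of zero length. Bonk–Kleiner–Merenkov [BKM] treated totally geodesic boundary. For quasicircles, Bonsante–Danciger–Maloni–Schlenker [BDMS] proved existence and left uniqueness open.

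### New results

We use the Klein model, with sphere at infinity $S^2$. Let $K\subset\mathbb H^3$ be closed and convex, of dimension at least 2. Write $\overline K$ for its closure in the closed ball, and $\Lambda=\overline K\cap S^2$. Its *full boundary* is the topological sphere
$$\Sigma=\partial K\sqcup\Lambda .$$
If $\dim K=2$, then $\Sigma$ means the double of $\overline K$ along its relative boundary. Primes refer to a second such set $K'$.

A map between subsets of $S^2$ has *null graph* if its graph in $S^2\times S^2$ has zero 2-dimensional Hausdorff measure. The restriction of a quasiconformal map to a compact set of zero area has null graph (Lemma 1).

**Theorem A.** *Let $\varphi:\Sigma\to\Sigma'$ be an orientation-preserving homeomorphism with $\varphi(\Lambda)=\Lambda'$. Suppose that $\varphi$ preserves lengths of curves in $\partial K$, is conformal on the interior of $\Lambda$, and has null graph on the frontier of $\Lambda$. Then $\varphi$ is induced by an isometry of $\mathbb H^3$.*

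**Theorem B.** *Let $K,K'$ be the convex hulls of closed sets $\Lambda,\Lambda'\subset S^2$, neither contained in a circle. Let $\varphi:\Sigma\to\Sigma'$ be an orientation-preserving homeomorphism with $\varphi(\Lambda)=\Lambda'$. Suppose that $\varphi$ maps one bending lamination onto the other, leaf to leaf, preserving the transverse measure, and that $\varphi|_\Lambda$ has null graph. Then $\varphi|_\Lambda$ is the restriction of a Möbius transformation.*

Call a group *Fuchsian* if its limit set lies in a circle.

**Corollary 1 (Thurston's conjectures).** *Let $\Gamma$ be a finitely generated, torsion-free, non-elementary Kleinian group with nonempty domain of discontinuity. Two quasiconformal deformations of $\Gamma$ are conjugate representations if either*

1. *their convex core boundaries have the same marked hyperbolic metric, or*
2. *neither is Fuchsian and they have the same marked bending measured lamination.*

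By the Ending Lamination Theorem [BCM, Bow], the quasiconformal class is determined by the marked topological type, the parabolic locus and the ending laminations. So in the classification of Kleinian groups, the conformal boundary may be replaced by the induced metric or, for non-Fuchsian groups, by the bending lamination.

**Corollary 2.** *Let $M,M'$ be compact connected hyperbolic 3-manifolds with nonempty convex boundary, with no regularity assumed. A homeomorphism $M\to M'$ that preserves lengths of curves in the boundary is homotopic, relative to the boundary, to an isometry.*

**Corollary 3.** *Fix $k\in[-1,0)$. Associate to a normalised quasicircle the gluing map between the two surfaces of curvature $k$ that span it, as in [BDMS]. (For $k=-1$ these are the two sides of its convex hull.) This is a bijection onto universal Teichmüller space.*

These are uniqueness results: the surjectivity in Corollary 3 is due to [BDMS]. Unlike [LLR, Z], Theorem A assumes that the boundary isometry extends to infinity.

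Both proofs place the two sets in an arbitrary relative position. A Lefschetz number shows that a certain kind of coincidence happens at most twice. If the sets are not congruent, we find a position in which it happens three times. The model is the fixed point index method of He–Schramm [HS] for circle domains. For compact $K$, Section 3 is a short proof of Pogorelov's theorem in $\mathbb H^3$.

## 2. Preliminaries

Let $r$ be the nearest point retraction onto $\overline K$. We use these standard properties [EM, §§1.2–1.3].

* It defines a continuous map $\overline{\mathbb H^3}\setminus K\to\Sigma$. If $\dim K=2$, a point goes to the sheet facing it.
* The preimage of $x\in\partial K$ is the union of the outer normal rays at $x$, with $x$ removed. The preimage of $\xi\in\Lambda$ is $\{\xi\}$.
* It multiplies lengths of curves at distance at least $d$ from $K$ by at most $1/\cosh d$.

We orient $\Sigma$ by the outer normal. Then $r:S^2\to\Sigma$ has degree one. Indeed, if $\dim K=3$ it is homotopic to radial projection from an interior point. If $\dim K=2$ it maps each hemisphere to one sheet, with degree one on the equator.

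**Lemma 1.** *(a) If $f:E\to S^2$ has null graph, then for almost every $g\in\mathrm{PSL}_2(\mathbb C)$ the map $gf$ has no fixed point in $E$.*

*(b) A quasiconformal homeomorphism $f$ of $S^2$ has null graph on any compact set $E$ of zero area.*

*Proof.* (a) The manifold $\{(g,x,y):gy=x\}$ fibres over $S^2\times S^2$ with 4-dimensional fibres. The part over the graph has zero 6-dimensional Hausdorff measure. So does its projection to the 6-dimensional group.

(b) We may assume that $f(\infty)=\infty\notin E$. Quasisymmetry gives $(\operatorname{diam}fQ)^2\le C\operatorname{area}(fQ)$ for all squares $Q$. Cover $E$ by the dyadic squares of side $2^{-n}$ that meet it. Since $E$ and $fE$ have zero area, $\sum\big((\operatorname{diam}Q)^2+(\operatorname{diam}fQ)^2\big)\to0$. ∎

## 3. Proof of Theorem A

If $\partial K=\emptyset$, then $\varphi$ is a conformal map of $S^2$. So assume $\partial K\ne\emptyset$.

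Let $g\in\mathrm{PSL}_2(\mathbb C)$, $x\in\partial K$ and $y=g\varphi(x)$. Call $x$

* a *plus point* for $g$ if $y\ne x$ and $y$ lies on an outer normal ray of $K$ at $x$;
* a *minus point* for $g$ if $y\neq x$ and $x$ lies on an outer normal ray of $gK'$ at $y$.

Interchanging the two convex sets interchanges these notions.

**Lemma 2.** *A plus point is an isolated fixed point of $f=r\circ g\varphi$, of index $1$. Plus and minus points persist under small changes of $g$.*

*Proof.* Near a plus point $x$, the map $g\varphi$ preserves lengths and stays a positive distance from $K$. So $f$ is a strict contraction of a small closed ball about $x$ in the path metric of $\partial K$. For nearby $g$ it remains a strict contraction of this ball into itself. Banach's theorem gives isolation and persistence.

For every large prime $p$, the iterate $f^p$ maps a fixed small Jordan disk about $x$ into its interior. Hence $\operatorname{ind}(f^p,x)=1$. The congruence $\operatorname{ind}(f^p,x)\equiv\operatorname{ind}(f,x)\pmod p$ [Do] now gives $\operatorname{ind}(f,x)=1$. ∎

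**Lemma 3.** *For every $g$, the total number of plus and minus points is at most two.*

*Proof.* By persistence it suffices to treat almost every $g$. For a given $x\in\partial K$, the equation $g\varphi(x)=x$ defines a 3-dimensional set of isometries. As $x$ varies, these sets form a locally Lipschitz 2-parameter family, so their union is null. By this and Lemma 1(a), we may assume that $y=g\varphi(x)$ differs from $x$ for all $x\in\Sigma\setminus\operatorname{int}\Lambda$. The holomorphic map $g\varphi$ then has finitely many fixed points in $\operatorname{int}\Lambda$, each of positive index. Rename $gK'$ and $g\varphi$ as $K'$ and $\varphi$.

Let $e_-(x)$ and $e_+(x)$ be the initial and terminal endpoints of the complete geodesic running from $x$ to $y$. On $\Lambda$ put $e_-(x)=x$ and $e_+(x)=y$. The maps $e_\pm:\Sigma\to S^2$ are continuous, and agree only at the fixed points just mentioned.

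A sphere minus a point is contractible. So we can change $e_-$ in small disks in $\operatorname{int}\Lambda$ about these points to make $e_-\neq e_+$ everywhere. Then $e_-$ is homotopic to the antipode of $e_+$, and $\deg e_++\deg e_-=0$. The self-maps
$$f_+=r\circ e_+,\qquad f_-=\varphi^{-1}\circ r'\circ e_-$$
of $\Sigma$ have Lefschetz numbers $1+\deg e_\pm$, whose sum is $2$.

On $\Lambda$, the map $f_-$ has no fixed point, since one would satisfy $e_-(x)=y=e_+(x)$. The fixed points of $f_+$ on $\Lambda$ are those of $\varphi$. They have positive index, since $f_+=\varphi$ near them.

On $\partial K$, the fixed points of $f_+$ are exactly the plus points. Near one of them, slide $y$ along the geodesic to $e_+(x)$ and apply $r$. The sliding point stays outside $K$ by convexity. This is a homotopy from $r\circ\varphi$ to $f_+$ with constant fixed set, so the index is $1$ by Lemma 2. Likewise, the fixed points of $f_-$ are the minus points, each of index $1$. The Lefschetz formula gives the bound. ∎

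Now take $x_1,x_2,x_3\in\partial K$, distinct as points of $\mathbb H^3$, and put $y_i=\varphi(x_i)$. Choose unit speed outer normal rays $c_i$ at $x_i$ and $c_i'$ at $y_i$. For $t\in\mathbb R^3$ set
$$p_i=c_i(\max(t_i,0)),\qquad q_i=c_i'(\max(-t_i,0)).$$
Normal rays at different points have different endpoints. Therefore, uniformly in $t$,
$$d(p_i,p_j)-d(q_i,q_j)=t_i+t_j+O(1)\qquad(i<j).$$
The linear map $t\mapsto(t_i+t_j)_{i<j}$ is invertible. By Brouwer's theorem, the three differences vanish simultaneously at some $t$. Then some $g\in\mathrm{PSL}_2(\mathbb C)$ satisfies $gq_i=p_i$ for all $i$. For this $g$, the point $x_i$ is a plus point if $t_i>0$ and a minus point if $t_i<0$.

We claim that $t=0$. Up to relabelling there are three other cases.

* *No $t_i$ is zero.* This contradicts Lemma 3.
* *Only $t_1$ is zero.* Compose $g$ with a small isometry taking $x_1$ to $c_1(\varepsilon)$. Then $x_1$ becomes a plus point and the other two points persist, contradicting Lemma 3.
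* *Only $t_3$ is nonzero.* By convexity, $d(c_1(\varepsilon),x_2)$ and $d(y_1,c_2'(\varepsilon'))$ increase strictly from the common value $d(x_1,x_2)>0$. Choose small $\varepsilon,\varepsilon'>0$ for which they are equal. An isometry near $g$ takes $y_1$ to $c_1(\varepsilon)$ and $c_2'(\varepsilon')$ to $x_2$. Now $x_1$ is a plus point, $x_2$ is a minus point, and the third point persists. This again contradicts Lemma 3.

Thus $d(x_i,x_j)=d(y_i,y_j)$. So $\varphi|_{\partial K}$ preserves distances in $\mathbb H^3$, and agrees with an isometry $h$. By continuity, $\varphi=h$ on $\Sigma\setminus\operatorname{int}\Lambda$.

Finally suppose $\operatorname{int}\Lambda\ne\emptyset$. The 3-dimensional convex sets $hK$ and $K'$ have the same boundary. So they are equal, after composing $h$ with a reflection if they are opposite half-spaces. The homeomorphism $h^{-1}\varphi$ of $\Sigma$ is the identity on an open set, so it preserves orientation. It is therefore holomorphic on $\operatorname{int}\Lambda$, and it is the identity on the frontier. The maximum principle, in a chart with $\infty\notin\Lambda$, shows that it is the identity. ∎

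## 4. Maximal disks

In Sections 4–6 we assume the hypotheses of Theorem B. In particular $\Lambda$ has zero area. Put $\Omega=S^2\setminus\Lambda$.

### Notation

Work in Minkowski space $\mathbb R^{3,1}$ with a base point $o\in K$, so $\langle o,o\rangle=-1$. Represent points of $S^2$ by null vectors $o+e$, where $e\in o^\perp$ is a unit vector. This fixes a round metric on $S^2$.

Identify a unit spacelike vector $P$ with the open disk $D=\{z:\langle z,P\rangle>0\}$. The disk with centre $o+c$ and radius $\rho$ is $(\cot\rho)\,o+c/\sin\rho$. We have $D'\subset D$ exactly when $P'-P$ lies in the closed future cone. The smaller disks tangent to $D$ at $\xi\in\partial D$ are $P+t\xi$ with $t>0$.

Let $T$ be the set of disks $D\subset\Omega$ with at least two *contact points*, that is, points of $\partial D\cap\Lambda$. The *core* of $D$ is the convex hull of its contact points in the Poincaré metric of $D$.

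A *gap* of $D$ is a component of $\partial D\setminus\Lambda$. It has three associated objects:

* its *leaf*, the geodesic of $D$ with the same endpoints;
* its *normal*, the unit vector $\ell\perp P$ such that $\langle\cdot,\ell\rangle$ vanishes at these endpoints and is positive on the gap;
* its *half-disk* $\{z\in D:\langle z,\ell\rangle>0\}$.

Thus $D$ is the disjoint union of its core and its half-disks.

### Standard facts

The following is Thurston's description of the convex hull boundary; see [EM, KP, KS].

**(F1)** The cores partition $\Omega$. The disk $\pi(z)\in T$ whose core contains $z$ depends continuously on $z$. It is the unique disk in $\Omega$ that maximises $\langle z,P\rangle$. The retraction $r$ maps each core onto the flat piece or bending line spanned by its contact points.

**(F2)** Lift the disks and cores to the universal cover of a component of $\Omega$. There each leaf separates, and any two cores are joined by an arc meeting every core in a connected set. The image of such an arc under $\pi$, parametrised by bending measure, will be called a *track* $P:[0,L]\to T$. Bending measure is the limit, over fine subdivisions, of the sum of the angles between consecutive disks.

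**(F3)** Tracks are the images of segments in the $\mathbb R$-tree dual to the bending lamination. A track enters and leaves a disk through distinct gaps. Every gap is used by some track, and two tracks leaving through the same gap agree initially. A concatenation of tracks without backtracking is a track. As $s\downarrow s_0$, the leaves crossed at time $s$ converge to the leaf through which the track leaves $P(s_0)$.

A finite union of tracks, possibly constant, is a finite graph. To see this, cut the tracks into pieces so short that, whenever two pieces meet, all their disks share a point. Two such pieces lift together to the tree, so their intersection is connected. Below, *graph* means such a union. These graphs play the role of the circle chains in [El].

For compact $N\subset\Omega$, the set $\pi(N)$ lies in a graph, because all cores near a given point meet one short transversal.

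Lift $\varphi$ to an orientation-preserving homeomorphism $F$ of $S^2$ with $r'F=\varphi r$. A nontrivial fibre of $r$ is an arc of normals at an atom of the bending measure, and there we let $F$ preserve angles. The map $F$ takes cores to cores. It gives a bijection $P\mapsto P'$ from $T$ to $T'$ that preserves gaps and parametrised tracks.

### Convexity of tracks

**Lemma 4.** *A track is Lipschitz, and $\dot P$ has bounded variation. The vectors $\dot P(s+)$ and $-\dot P(s-)$ are the normals of the gaps through which it leaves and enters $P(s)$. The measure*
$$\nu=\ddot P+P$$
*takes values in the closed future cone.*

*Proof.* Let $Q$ be a disk shortly after $P$ on the track, making angle $\theta$ with it. The unit tangent at $P$ to the de Sitter geodesic towards $Q$ is
$$m=(Q-P\cos\theta)/\sin\theta .$$
On $\partial D_P$, the function $\langle\cdot,m\rangle$ is positive exactly on the arc $\partial D_P\cap D_Q$. This arc misses $\Lambda$, so it lies in one gap. The core of $Q$ contains a point $z$ of the forward half-disk of $P$. By (F1), $\langle z,Q\rangle>\langle z,P\rangle>0$, so $\langle z,m\rangle>0$. Hence the arc lies in the forward gap.

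Let $a,b$ be the endpoints of that gap, and $\ell$ its normal. The function $\langle\cdot,m\rangle$ is nonpositive at $a$ and $b$. It is nonnegative at the contact points of $Q$, which accumulate at both $a$ and $b$ as $Q\to P$. So every limiting direction of $m$ is orthogonal to $P,a,b$, and $m\to\ell$.

Now inscribe a fine geodesic polygon in the track, parametrised by arclength. Its sides satisfy $\ddot P+P=0$. At a vertex, $\dot P$ jumps by the sum of the two outgoing unit tangents. These are normals of disjoint half-planes in the hyperbolic plane $P^\perp$, so their sum lies in the closed future cone.

By (F2) the polygons converge uniformly to the track. This proves the assertion about $\nu$ on $(0,L)$. For each $x\in\mathbb H^3$ the functions $\langle x,P(s)\rangle$ of the polygons are uniformly semiconcave. So their derivatives converge almost everywhere, and the track has unit speed. The previous paragraph identifies its one-sided derivatives. By (F3) these have limits at $0$ and $L$, so $\nu$ is finite. ∎

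### Rims

For each $D\in T$, extend $F|_{\partial D\cap\Lambda}$ over the gaps to an orientation-preserving homeomorphism $\partial D\to\partial D'$, written $\xi\mapsto\xi'$. An *element* is a pair $(P,\xi)$ with $P\in T$ and $\xi\in\partial D$. It is *real* if $\xi\in\Lambda$. Let $\tau\in o^\perp$ be the counterclockwise unit tangent to $\partial D$ at $\xi$.

Along a track, the right-hand endpoint $\xi$ of the leaf being crossed is a smooth function of $(P,\dot P)$. So it has bounded variation. Fill each jump with the counterclockwise arc of $\partial D(s)$. This gives a path of elements, the *right side* of the track. A *rim* is a finite concatenation of right sides of tracks and counterclockwise arcs of single circles.

Let $\sigma,v,v'\ge0$ be the speeds of $s,\xi,\xi'$ along a rim. Choose its parameter $u$ so that $\sigma+v+v'=1$. All the data are then Lipschitz in $u$, and almost everywhere
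$$\partial_uP\equiv\sigma\tau \pmod{\xi},\qquad \partial_u\xi=v\tau,\qquad \partial_uP'\equiv\sigma\tau' \pmod{\xi'},\qquad \partial_u\xi'=v'\tau'. \tag{1}$$

This is clear on the circular arcs. Elsewhere, $\ell=\dot P$ and $\tau$ are unit vectors orthogonal to $P$ and $\xi$, pointing the same way, so $\ell\equiv\tau\pmod\xi$. Differentiating $\langle\xi,P\rangle=\langle\xi,\ell\rangle=0$ gives, for the non-atomic parts of the measures,
$$\langle d\xi,P\rangle=0,\qquad \langle d\xi,\ell\rangle=-\langle\xi,\nu\rangle\ge0 .$$
This proves (1).

### Choosing a graph

A gap at a point of a graph $G$ is *free* if $G$ does not leave through it. Given $\delta>0$, a gap is *large* if its half-disk, or the corresponding half-disk for $\Lambda'$, has diameter at least $\delta$.

A graph has only finitely many large free gaps. Indeed, each disk has only finitely many. As $s\downarrow s_0$ along an edge, the free gaps at $P(s)$ are trapped between two leaves with the same limit, so their half-disks shrink to points. Compactness of $G$ finishes the argument.

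**Lemma 5.** *For every $\delta>0$ and compact $N\subset\Omega$, some graph containing $\pi(N)$ has no large free gap.*

*Proof. Step 1.* There are $\eta>0$ and a compact set $N_1$, with $N\subset N_1\subset\Omega$, such that every large gap starts a track of length at most $\pi/2-\eta$ ending in $\pi(N_1)$.

Work on the side, primed or unprimed, where the half-disk is large. It is an intersection of two orthogonal disks. So it contains a point $z$ whose distance from $\partial D$, and hence from $\Lambda$, is bounded below in terms of $\delta$. These points $z$, transported by $F^{-1}$ if necessary, lie in a compact set $N_1$.

Lift $D$, and take the track from its core to the core containing the lift of $z$. Put $f(s)=\langle z,P(s)\rangle$. While $f>0$ and $s<L$, the point $z$ lies in the forward half-disk, so $\dot f(s+)>0$. Thus $f$ is positive and increasing. By Lemma 4, $\ddot f+f\le0$. Sturm comparison backwards from $L$ gives $L<\pi/2$ and $f(0)\le f(L)\cos L$.

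Here $f(0)$ is bounded below by the choice of $z$. Also $f(L)$ is bounded above, since disks missing $\Lambda$ have radius bounded away from $\pi$. So $\cos L$ is bounded below.

*Step 2.* All tracks of length at most $\pi-2\eta$ with both ends in $\pi(N_1)$ lie in one graph $G_1$.

Put $f=-\langle o,P\rangle\ge0$, so that $\ddot f+f\ge0$. The values $f(0),f(L)$ are uniformly bounded. Since $L\le\pi-2\eta$, Sturm comparison bounds $f$ on $[0,L]$.

Write $P(0)=\pi(z)$ with $z\in N_1$. The point $r(z)$ is at bounded distance from $o$, and $\langle r(z),\dot P(0+)\rangle\le0$. Hence $\dot f(0+)\ge-C$. Likewise $\dot f(L-)\le C$. Since $\ddot f\ge -f$, this bounds $\dot f$ on $[0,L]$.

So the orthonormal pairs $(P,\dot P)$ lie in a compact set. Each leaf crossed therefore contains a point at a definite distance from $\partial D$, and hence from $\Lambda$. Thus all these tracks lie in $\pi(N_2)$ for some compact $N_2\supset N_1$ in $\Omega$. Choose $G_1\supset\pi(N_2)$.

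*Step 3.* For each of the finitely many large free gaps of $G_1$, add the track from Step 1. Call the result $G$. A large free gap of $G$ would lie at a point $Q\notin G_1$ of an added track. Then two tracks of length at most $\pi/2-\eta$ would lead from $Q$ to $\pi(N_1)$ through different gaps. By Step 2 their union lies in $G_1$, a contradiction. ∎

## 5. The index bound for bending

Call an element *special* if $\xi'\neq\xi$ and
$$P+t\xi=P'+t'\xi'\quad\text{for some }t,t'>0 .$$
This says that one smaller disk is tangent to $D$ at $\xi$ and to $D'$ at $\xi'$. In that case $\xi\in D'$ and $\xi'\in D$, so neither of $D,D'$ contains the other.

**Proposition 6.** *If $F$ has no fixed point on $\Lambda$, then at most two real elements are special.*

We count coincidences of pairs of maps $(z,w)$ from an oriented surface to $S^2$, using the local degree of $z-w$ in a chart. Equivalently, we count intersections with the diagonal of $S^2\times S^2$.

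Let $\rho,\rho'$ be the radii of $D,D'$. For a rim and $R\in[0,\pi]$, let $E(u,R)\subset \overline D$ be the disk of radius $\min(R,\rho)$ tangent to $D$ at $\xi$, and let $z(u,R)$ be its centre. Define $E'$ and its centre $w$ in the same way from $D',\xi'$. Where $\xi\ne\xi'$, special elements are exactly the coincidences $z=w$ with $R<\min(\rho,\rho')$.

**Lemma 7.** *Near a special coincidence, $z-w$ is an orientation-preserving bi-Lipschitz homeomorphism. In particular the coincidence has index $1$, and it persists when the primed data are moved by a small Möbius transformation.*

*Proof.* We have $E=P+t\xi$ with $t=\cot R-\cot\rho>0$. Since $\partial_uE\perp o$, formula (1) gives
$$\partial_uz=\beta\tau,\qquad \beta=(\sigma+tv)\sin R .$$
Also $\partial_Rz=n$, where $(\tau,n)$ is a positive orthonormal frame at $z$. The same holds with primes for $w$. At the coincidence $n\ne n'$, because $\xi\neq\xi'$. Using the frames at that point,
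$$\det(\beta\tau-\beta'\tau',\,n-n')=(\beta+\beta')\,(1-\langle n,n'\rangle).$$
Nearby, $\beta,\beta'\ge0$, and $\beta+\beta'$ lies between two positive constants. So on a small neighbourhood the differentials of $z-w$ lie in a compact convex set of matrices of positive determinant. Clarke's inverse function theorem for Lipschitz maps [Cl] applies. ∎

*Proof of Proposition 6.* Suppose that three real elements are special.

**Step 1: a surface with coincidence number 2.** Choose $\delta$ with $0<2\delta<\min_{\Lambda}d(\xi,F\xi)$. The fixed set of $F$ is compact in $\Omega$. Let $N\subset\Omega$ be a compact neighbourhood of it that meets the cores of the three given disks. Take $G$ from Lemma 5, and put
$$X=\{(P,z):P\in G,\ z\in\overline D,\ \langle z,\ell\rangle\le0\text{ for the normal $\ell$ of each non-free gap of }P\}.$$
So $X$ consists of the closed cores over $G$, with the closed half-disks of the free gaps attached.

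Over an edge of $G$, parametrise the two sides so that they always lie over the same disk. The geodesics of the disks joining the two sides then sweep out a band. Thus $X$ is a compact oriented surface, a ribbon neighbourhood of $G$. Its boundary consists of finitely many closed rims, which together run along each edge once in each direction. They contain all real elements over $G$.

Define $w=F(z)$ on the closed cores and $w=\xi'$ on $\partial X$. Extend $w$ over each free half-disk as a homeomorphism to the corresponding primed half-disk. The result is continuous, because the free half-disks shrink to points on both sides.

By the choice of $\delta$, there is no coincidence on $\partial X$ or on a free half-disk. So the coincidences of $(z,w)$ are the fixed points of $F$. Their total index is the Lefschetz number of $F$, which is $2$.

**Step 2: general position.** Move all primed data, including $w$, by a small Möbius transformation. The total index stays $2$. By Lemma 7 there are still three special elements on $\partial X$, which need no longer be real.

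For almost every such move, each point of $G$ with $\langle P,P'\rangle=1$ has the following properties:

1. it is interior to an edge and has exactly two contact points;
2. no contact point of $D$ lies on $\partial D'$, and no contact point of $D'$ lies on $\partial D$;
3. $\frac{d}{ds}\langle P,P'\rangle\neq0$.

Indeed, (1) excludes countably many hypersurfaces in the group. For fixed disks and leaves, failure of (2) or (3) together with $\langle P,P'\rangle=1$ has codimension two. By Lemma 4 these data range over a set of finite length, so the excluded set is null.

Consequently $D\neq D'$ throughout $G$. The sets $\{D'\subset D\}$ and $\{D\subset D'\}$ are disjoint finite subgraphs. Their frontier points in $G$ are the finitely many points where the disks are internally tangent.

**Step 3: a second filling.** Let $W$ be the mapping cylinder of $\partial X\to G$. It is $\partial X\times[0,\pi]$, with the end $R=\pi$ collapsed to $G$. The centre maps $z(u,R),w(u,R)$ are defined on $W$, and agree with those of Step 1 on $\partial X$.

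Both $X$ and $W$ define 2-chains, with the same boundary, in
$$Y=\{(P,z,w):P\in G,\ z\in\overline D,\ w\in\overline{D'}\}.$$
Since $Y$ is homotopy equivalent to a graph, $H_2(Y)=0$. So the total coincidence index on $W$ is also $2$.

At a coincidence on $W$, the disks $E,E'$ are concentric. If $R<\min(\rho,\rho')$, the coincidence is special and has index $1$. Otherwise one of $D,D'$ contains the other. It therefore suffices to show that each component $A$ of $\{D'\subset D\}$ contributes a nonnegative index. Components of $\{D\subset D'\}$ are symmetric, since $z-w$ and $w-z$ have the same degree.

**Step 4: the contribution of $A$.** Call a frontier point of $A$ an *exit* if the point of tangency lies in the gap of $D$ through which $G$ leaves $A$. We claim that the contribution is
$$\chi(A)-\#\{\text{exits}\}. \tag{2}$$

Over $A$, deform $w$ to the centre $c'$ of $D'$. To do this, give $E'$ the radius $\min(\max(R,R_0),\rho')$ and let $R_0$ increase from $0$ to $\pi$. No coincidence occurs on $\partial X$, because $\xi\notin\overline{D'}$.

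No coincidence occurs over a frontier point either. There, concentricity would give one of two things. Either $E\subset E'$, so that $\xi\in\overline{D'}$, contrary to Step 2. Or $\overline{D'}=\overline{E'}\subset E\subset D$, contrary to tangency. So the contribution of $A$ is well defined, and equals that of $(z,c')$.

At each frontier point, attach the sector of $D$ formed by the radii to the outgoing gap. The point $c'$ lies on the radius to the point of tangency. So the sector contributes $1$ at an exit, and $0$ otherwise.

On the boundary of the enlarged surface, $z\in\partial D$ and $c'\in D$. Its total index is thus the winding number of $z$ around $\partial D$, in a trivialisation of the disk bundle over $A$. This number is $\chi(A)$. To see this, cut $A$ at a disk with two contact points. The cut adds two complementary sectors, so it raises both numbers by one. Finitely many cuts reduce $A$ to small stars and arcs. For each of these, the boundary is uniformly close to a loop running once around a single circle, so both numbers equal $1$. This proves (2).

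**Step 5: the contribution is nonnegative.** Here we use equality of the bending measures. Along a track in $A$, the vector $V=P'-P$ lies in the closed future cone. Put
$$\alpha=\langle V,\dot P+\dot P'\rangle .$$
Both tracks have unit speed, so $\langle\dot V,\dot P+\dot P'\rangle=0$. Also $\langle V,P+P'\rangle=0$. Lemma 4 therefore gives
$$d\alpha=\langle V,\nu+\nu'\rangle\le0. \tag{3}$$

Suppose the track ends at an exit. There $V$ is a positive multiple of the point of tangency, so $\langle V,\dot P\rangle>0$. Since $\langle V,V\rangle$ reaches $0$ from below, $\langle V,\dot P'\rangle\ge\langle V,\dot P\rangle$. Hence $\alpha>0$ at the end. Reversing direction, a track that starts at an exit starts with $\alpha<0$.

By (3), no nonconstant track in $A$ runs from an exit to an exit. So if $A$ has an exit, it is a tree with exactly one exit, and (2) equals $0$.

Suppose $A$ has no exit and $\chi(A)<0$. Then some closed path without backtracking in $A$ passes through a vertex of valence at least three. At that vertex $V$ is timelike, by Step 2. The measure $\nu$ has a nonzero atom there, because the two gaps used are not complementary. By (3), $\alpha$ strictly decreases around the closed path, which is impossible.

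So (2) is always nonnegative. The total index is then at least $3$, a contradiction. ∎

## 6. Proof of Theorem B

### There are enough real elements

Let $U\subset S^2$ be open and meet $\Lambda$. We claim that some rim has $\xi(u)\in U\cap\Lambda$ for a set of parameters of positive measure.

Choose $z\in\Omega$ very near a point of $U\cap\Lambda$. Then $r(z)$ is near that point, and lies in the convex hull of the contact points of $D=\pi(z)$. So $D$ has a contact point in $U$. If $U\cap\Lambda$ contains an arc of $\partial D$, use that arc. Otherwise some gap of $D$ has an endpoint in $U$. Take a short track through that gap, and use the appropriate side. Its real parameters have measure at least the length of the track.

Fix a countable family of rims which does this for every $U$ in a countable base. Below, "almost every triple" refers to real parameters $u_1,u_2,u_3$ on these rims for which $\xi_1,\xi_2,\xi_3$ are distinct.

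### Matching three small disks

For small $\varepsilon\in\mathbb R^3$, we look for $\mu_j>0$ and $g\in\mathrm{SO}^+(3,1)=\mathrm{PSL}_2(\mathbb C)$ with
$$g(\mu_j\xi_j'+\varepsilon_jP_j')=\xi_j+\varepsilon_jP_j\qquad(j=1,2,3). \tag{4}$$
This amounts to equality of two Gram matrices. Their diagonal entries agree. At $\varepsilon=0$ the other equations read
$$\mu_j\mu_k=\langle\xi_j,\xi_k\rangle/\langle\xi'_j,\xi'_k\rangle ,$$
and have a unique, nondegenerate positive solution. The implicit function theorem gives $g=g(u,\varepsilon)$, analytic in $\varepsilon$ and locally Lipschitz in $(u,\varepsilon)$. The map $g(u,0)$ takes each point $\xi'_j$ to $\xi_j$.

Let $Z$ be the set of $(u,\varepsilon)$ such that, for all $j$, the parameter $u_j$ is real, $\varepsilon_j>0$, and $g\xi_j'\ne\xi_j$ in $S^2$. For these parameters, (4) gives three special real elements for $gF$. By Proposition 6, $gF$ has a fixed point on $\Lambda$. By Lemma 1(a), $g(Z)$ is null.

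On the other hand, the differential of $(u,\varepsilon)\mapsto g$ is injective almost everywhere on $Z$. Indeed, a vector in its kernel solves the linearisation of the three equations $z=w$ with $g$ held fixed. By the determinant in Lemma 7, it changes neither the $u_j$ nor the three radii, so it is zero. Source and target both have dimension six, so the area formula shows that $Z$ is null.

By Fubini's theorem and analyticity, for almost every triple there is an index $j$ such that $g(u,\varepsilon)\xi_j'=\xi_j$ for *all* small $\varepsilon$.

### The normals agree

Consider the triples for which $j=1$. Apply separate Möbius transformations to the two configurations, depending only on $u_1$, so that
$$\xi_1=\xi_1'=\infty,\qquad D_1=D_1'=\{\operatorname{Im}z>0\}. \tag{5}$$
By (4), every $g(u,\varepsilon)$ has the form $z\mapsto\lambda z+b$ with $\lambda>0$. Taking $\varepsilon=0$ gives
$$\arg(\xi_2-\xi_3)=\arg(\xi_2'-\xi_3')=:\psi. \tag{6}$$

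Let $n_j,n_j'\in\mathbb C$ be the inner unit normals of $D_j,D'_j$ at $\xi_j,\xi'_j$. Take $\varepsilon_3=0<\varepsilon_2$. Then $g\xi'_3=\xi_3$, so $g\xi_2'$ lies on the line through $\xi_2$ and $\xi_3$. The second common disk in (4), of Euclidean radius $d$ say, has centre
$$\xi_2+d\,n_2=g\xi_2'+d\,n_2' .$$
So $n_2-n_2'$ is parallel to $e^{i\psi}$. Hence either $n_2=n_2'$, or
$$n_2n_2'=-e^{2i\psi},\qquad \operatorname{Re}(e^{-i\psi}n_2)=-\operatorname{Re}(e^{-i\psi}n_2')\ne0. \tag{7}$$

Suppose (7) holds on a set of positive measure. Fix $u_1,u_3$ so that it holds for a set of $u_2$ of positive measure. Differentiate at a density point of that set where (1) holds. The points $\xi_2,\xi_2'$ move in the directions $-in_2,-in_2'$ with nonnegative speeds. By (7), these motions change the two arguments in (6) in opposite senses. So $v=v'=0$, $\partial_{u_2}\psi=0$ and $\sigma=1$.

By (1), both $n_2$ and $n_2'$ then turn clockwise at unit speed. This contradicts $n_2n_2'=-e^{2i\psi}$. Thus $n_2=n_2'$ almost everywhere, and likewise $n_3=n_3'$.

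We have proved a statement that is symmetric in the indices: *for almost every triple, $g(u,0)$ carries the inner normal direction of $D_j'$ at $\xi'_j$ to that of $D_j$ at $\xi_j$, for all three $j$.*

### Conclusion

Fix a typical $u_1$ and normalise as in (5). By the last statement, (6) holds for almost every $(u_2,u_3)$. By continuity and our choice of rims, $F(x)-F(y)$ is parallel to $x-y$ for all distinct $x,y\in\Lambda\setminus\{\infty\}$.

Since $\Lambda$ is not contained in a circle, it contains three non-collinear finite points. Their triangle and its image have parallel sides. After composing $F$ with a map $z\mapsto\lambda z+b$ with $\lambda$ real, we may assume that $F$ fixes all three. Any other finite point of $\Lambda$ is joined to these points by at least two distinct lines. Its image lies on both lines, so it is fixed too. Hence $\varphi|_\Lambda=F|_\Lambda$ is Möbius. ∎

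## 7. Proofs of the corollaries

**Corollary 1.** Let $f$ be the quasiconformal conjugacy between the two deformed groups, and let $K,K'$ be the convex hulls of their limit sets. By Ahlfors' finiteness theorem, the convex core boundaries have finite type. The limit sets have zero area, by tameness [Ag, CG] and Canary's theorem [Ca]. So $f|_\Lambda$ has null graph.

Choose a homeomorphism between the convex core boundaries, in the isotopy class given by $f$. In case 1 take an isometry. In case 2 take a homeomorphism matching the measured laminations. This is possible because the geodesic realisations of a measured lamination in two finite-area metrics are ambiently isotopic. Lift it to an equivariant homeomorphism $\varphi:\partial K\to\partial K'$, and put $\varphi=f$ on $\Lambda$.

We check continuity. Let $x_n\in\partial K$ tend to $\xi\in\Lambda$. After passing to a subsequence, there are two possibilities.

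* The $x_n$ project into a compact part of the quotient surface. Then $x_n$ is at bounded distance from $\gamma_no$, and $\varphi(x_n)$ from $\gamma_n'o$, where $\gamma_n'=f\gamma_nf^{-1}$. Convergence of orbits is detected by the dynamics on $S^2$, so $\varphi(x_n)\to f(\xi)$.
* The projections go out a cusp. Fix invariant families of disjoint horoballs for the two groups. Then $x_n$ lies in a horoball based at some $\xi_n$, and $\varphi(x_n)$ lies in the horoball based at $f(\xi_n)$. If the $\xi_n$ are distinct, these horoballs shrink to points. If they are constant, then $\xi_n=\xi$, and $\varphi(x_n)$ leaves compact sets inside one horoball. Either way $\varphi(x_n)\to f(\xi)$.

So $\varphi:\Sigma\to\Sigma'$ is a homeomorphism. Theorem A or Theorem B shows that $f|_\Lambda$ is Möbius. In the Fuchsian case of 1, we compose with the reflection in the invariant circle if necessary. This Möbius map conjugates the two representations. ∎

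**Corollary 2.** The universal covers develop injectively onto closed convex sets $K,K'$ [CEG, §I.1.4], on which the holonomy groups act cocompactly. The lifted homeomorphism is a quasi-isometry, so it extends to a homeomorphism $\overline K\to\overline{K'}$. After reflecting $K'$ if necessary, it preserves orientation.

The limit sets have zero area. If they are finite, the map between them has null graph trivially. Otherwise apply Marden's isomorphism theorem [Ma, Theorem 8.1] to the orientation covers: an isomorphism of convex cocompact groups induced by an orientation-preserving homeomorphism of the manifolds is induced by a quasiconformal map. So the graph is null by Lemma 1.

By Theorem A, the boundary map is the restriction of an isometry $K\to K'$. This isometry is equivariant, because it is determined by its values on $\Sigma$. The straight line homotopy from the lifted homeomorphism to it is equivariant, and is constant on the boundary. ∎

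**Corollary 3.** Surjectivity is Theorems A and B of [BDMS]. Suppose two quasicircles $C,C'$, normalised to pass through $0,1,\infty$, have the same gluing map. By definition, the normalised isometries between their upper surfaces and between their lower surfaces then have the same boundary values. Together they give a homeomorphism $\varphi:\Sigma\to\Sigma'$ that preserves lengths and fixes $0,1,\infty$.

Each spanning surface is quasiconformally equivalent to the complementary domain it faces, by a map extending to the identity on the quasicircle. For $k=-1$ this is the Sullivan–Epstein–Marden theorem [EM]. For $k>-1$ the hyperbolic Gauss map is such a map, because the principal curvatures are positive and bounded [BDMS].

So $\varphi|_C$ extends to a homeomorphism of $S^2$ that is quasiconformal off $C$. Quasicircles are removable, so this extension is quasiconformal. By Lemma 1 and Theorem A, $\varphi|_C$ is Möbius. It fixes three points, so $C=C'$. ∎
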